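\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sM}{\mathscr M}
\newcommand{\sE}{\mathscr E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\uf}{\underline f}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[On the absence of finite time condensation]{On the absence of finite time condensation for the dynamically screened Boltzmann equation for bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

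\begin{document}

\begin{abstract}
Radial solutions of the Boltzmann--Nordheim equation with supercritical mass blow up in finite time. We prove that this singularity disappears when the contact interaction is dynamically screened, that is, for the bosonic quantum Lenard--Balescu (or large-$N$) kinetic equation. For every repulsive coupling, and for radial data of any size with a Gaussian lower bound and polynomial decay, there is a unique global solution. Its supremum grows at most exponentially, at a rate bounded independently of the coupling. If the mass is supercritical, the solution condenses, but only in infinite time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kinetic theory describes the onset of Bose--Einstein condensation through the occupation numbers of the momentum modes. In the classical model of Nordheim \cite{Nordheim}, particles scatter through their bare interaction. Once the modes are highly occupied, however, the gas screens this interaction. A collision operator that includes the screening goes back to Balescu \cite{Balescu}. For contact interactions it arises from the $1/N$ expansion of an $N$-component Bose gas, and it is the basis of the kinetic theory of non-thermal fixed points \cite{POBB,CPG,WBB}.

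After normalizing the constants, the equation reads
\begin{equation}\label{Eq}
\begin{aligned}
\partial_t f\ =\ &\iiint_{\mathbb R^{3\times3}}\dd k_1\dd k_2\dd k_3\,
\frac{g^2\,\delta(k+k_1-k_2-k_3)\,\delta(|k|^2+|k_1|^2-|k_2|^2-|k_3|^2)}{|\eps(|k_2|^2-|k|^2,k_2-k)|^2}\\
&\times\big[f_2f_3(1+f)(1+f_1)-ff_1(1+f_2)(1+f_3)\big],\qquad f(0,k)=f_0(k).
\end{aligned}
\end{equation}
Here $f_i=f(t,k_i)$ for $i=1,2,3$, $g>0$ is the coupling constant, and the dielectric function is determined by the solution:
\begin{equation}\label{Dielectric}
\eps(\omega,\mathbf p)\ =\ 1+g\int_{\mathbb R^3}\frac{f(t,q)-f(t,q+\mathbf p)}{|q+\mathbf p|^2-|q|^2-\omega-i0}\dd q .
\end{equation}

If $\eps$ is replaced by $1$, then \eqref{Eq} is the Boltzmann--Nordheim equation for hard spheres. For that equation, Escobedo and Vel\'azquez \cite{EV1,EV2} proved that every bounded, sufficiently decaying radial solution with supercritical mass blows up in finite time. For \eqref{Eq}, the physics literature predicts the opposite behavior. The scaling analysis of \cite{POBB,CPG} gives a distribution whose width shrinks like $t^{-1/2}$, so that the condensate should appear only at $t=\infty$. Experiments \cite{Speed} have found that the growth of coherence is limited by a speed that does not depend on the coupling. To our knowledge, neither the absence of blow-up nor the well-posedness of \eqref{Eq} has been proved.

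We establish both for radial data of arbitrary size and for every $g>0$. If $\sM$ and $\sE$ are the mass and the energy, we show that
\begin{equation}\label{Growth}
1+\|f(t)\|_{L^\infty}\ \le\ (1+\|f_0\|_{L^\infty})\,e^{\Omega t},\qquad \Omega=C_0\min\{g\sM,\ \sE/\sM\},
\end{equation}
with an absolute constant $C_0$. We also show that supercritical solutions concentrate their excess mass at $k=0$ as $t\to\infty$.

The main difficulty is that screening does not always weaken the interaction. The kernel is very large near the zeros of $\eps$, which describe undamped collective waves, and bounds on the mass, the energy and $\|f\|_{L^\infty}$ do not keep $\eps$ away from zero. Our proof has three ingredients. The first is a pair of sum rules. The classical Kramers--Kronig sum rules \cite{PN} integrate $\Im(1/\eps)$ over the energy transfer at fixed momentum transfer. We show that there is also a Herglotz structure at fixed \emph{energy} transfer, which is what the radial collision operator requires. This controls the Bose-stimulated growth, and the rest of the operator obeys a maximum principle. The second ingredient is convexity. Opposite shifts of the energy occur at the same rate, so convex functions are subsolutions up to a boundary term, however large that rate is. Escobedo and Vel\'azquez \cite{EV3} and Staffilani and Tran \cite{ST1} pair opposite energy shifts in this way against convex test functions; we apply the pairing to a barrier. Third, $\eps$ can be small only near an accumulation of mass. Collisions then populate the neighboring energies, and this damps the wave.

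Let us place the result among earlier works. For kernels that do not depend on the solution, long time concentration and finite time condensation were studied by Lu \cite{Lu1,Lu2}, and condensation for general dispersion relations in \cite{ST2}. Condensation in finite time is known to fail for certain prescribed kernels that vanish at low energies; see Cai and Lu \cite{CaiLu} and Luo and Liu \cite{LuoLiu}. For the classical Lenard--Balescu equation with smooth potentials, Duerinckx and Winter \cite{DW} proved global well-posedness near equilibrium and local well-posedness away from it. Jung and Nguyen \cite{JN} extended the near-equilibrium theory to the periodic box. Le Bihan \cite{LB} studied a quadratic version of the quantum equation, which has no Bose factors.

\section{The Settings}

All functions are radial. We write $f=f(y)$ with $y=|k|^2$, and $\jy=1+y$. The mass and the energy are
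\[
\sM=2\pi\int_0^\infty f\,y^{1/2}\dd y,\qquad \sE=2\pi\int_0^\infty f\,y^{3/2}\dd y .
\]
The critical mass $\sM_c(\sE)$ is the mass of the distribution $(e^{\beta y}-1)^{-1}$ whose energy is $\sE$. It is a constant multiple of $\sE^{3/5}$.

\begin{definition}
A function $f$ is admissible if there are $c,\beta,K>0$ such that
\begin{equation}\label{Adm}
ce^{-\beta y}\le f(y)\le K\jy^{-2}\quad\text{a.e.},\qquad \int_0^\infty f\,y^{5/2}\dd y\le K .
\end{equation}
A solution of \eqref{Eq} on $[0,T]$ is a measurable function such that $f(t)$ is admissible with constants independent of $t\in[0,T]$, and such that, for a.e.\ $y$, the map $t\mapsto f(t,y)$ is absolutely continuous and satisfies \eqref{Eq}. A global solution is a solution on every $[0,T]$.
\end{definition}

\begin{theorem}\label{Main}
Let $g>0$, and let $f_0$ be admissible, with mass $\sM$ and energy $\sE$.
\begin{itemize}
\item[(I)] Equation \eqref{Eq} has a global solution. It is unique on every interval $[0,T]$, and it conserves the mass and the energy.
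\item[(II)] The solution satisfies \eqref{Growth} for all $t\ge0$.
\item[(III)] If $\sM>\sM_c(\sE)$, then $\|f(t)\|_{L^\infty}\to\infty$ as $t\to\infty$. Moreover, there is a set $\mathcal T\subset(0,\infty)$ of finite measure such that, for every $\rho>0$,
\begin{equation}\label{Cond}
\liminf_{t\to\infty,\ t\notin\mathcal T}\ \int_{|k|<\rho}f(t,k)\dd k\ \ge\ \sM-\sM_c(\sE).
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
A Gaussian with $\sM>\sM_c(\sE)$ is admissible. It blows up in finite time without screening \cite{EV2}, and it remains bounded on every finite time interval under \eqref{Eq}, however small $g$ is. The bound \eqref{Growth} is weaker than the predicted growth $t^{3/2}$ of the peak, which we do not prove.
\end{remark}

\subsection{The collision operator in energy variables}

Set $F(y)=\int_y^\infty f(a)\dd a$ and, for $\Im z\ge0$,
\begin{equation}\label{DefH}
H(z)=\pi\int_{\mathbb R}\frac{F(s^2)}{s-z}\dd s=\pi\int_0^\infty f(a)L_a(z)\dd a,\qquad L_a(z)=\int_{-\sqrt a}^{\sqrt a}\frac{\dd s}{s-z}.
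\end{equation}
On the real axis, $L_a(z)=\log\big|\frac{z-\sqrt a}{z+\sqrt a}\big|+i\pi\mathbf 1_{|z|<\sqrt a}$. Suppose that $0\le f\le B$ has finite mass and energy. Then $s\mapsto F(s^2)$ is bounded in the Sobolev space $H^1(\mathbb R)$ in terms of $B,\sM,\sE$. Hence $H$ is continuous on the closed upper half-plane, and
\begin{equation}\label{Basic}
F(y)\le C\jy^{-3/2},\qquad \|H\|_{L^\infty}\le C,\qquad C=C(B,\sM,\sE).
\end{equation}

Let $\omega>0$, $p=|\mathbf p|$, $z_1=(\omega-p^2)/(2p)$ and $z_2=(\omega+p^2)/(2p)$. Integrating \eqref{Dielectric} over the planes orthogonal to $\mathbf p$ gives $\eps=1+g(H(z_1)-H(z_2))/(2p)$. We replace $p$ by the variable $x=z_1^2$. Then $z_2=\sqrt{x+\omega}$, and each $x>0$ corresponds to two values of $p$:
\begin{equation}\label{Branches}
p_\pm=\sqrt{x+\omega}\pm\sqrt x,\qquad
\eps_\pm=1+\frac g{2p_\pm}\Big[H(\mp\sqrt x)-H(\sqrt{x+\omega})\Big].
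\end{equation}
Define
\[
A(x,\omega)=\int_x^{x+\omega}f(a)\dd a,\qquad G(x,\omega)=\int_x^\infty f(a+\omega)(1+f(a))\dd a .
\]
Then $G+A=\int_x^\infty f(a)(1+f(a+\omega))\dd a$, and
\begin{equation}\label{GA}
\Im\eps_\pm=\frac{\pi^2gA}{2p_\pm},\qquad 1\le\frac{G}{F(x+\omega)}\le 1+B,\qquad 1\le \frac{G+A}{F(x)}\le 1+B .
\end{equation}

Consider the part of \eqref{Eq} where $|k_2|^2=y+\omega$. There $\dd k_2=\pi y^{-1/2}p\dd p\dd\omega$, subject to $x<y$. The integral in $k_1,k_3$ becomes $\frac\pi{2p}\int_x^\infty\dd a$, with $|k_3|^2=a$ and $|k_1|^2=a+\omega$. The part where $|k_2|^2=y-\omega$ is symmetric, since $|\eps|$ is even in $\omega$. Using $|\partial_xp_\pm|=p_\pm/(2\sqrt{x(x+\omega)})$, we arrive at the kernel
\begin{equation}\label{Kernel}
w=w_++w_-,\qquad w_\pm(x,\omega)=\frac{\pi^2g^2\,p_\pm}{4|\eps_\pm|^2\sqrt{x(x+\omega)}},
\end{equation}
and at the equation $\partial_tf=\cG-\nu f$, where
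\begin{equation}\label{GainLoss}
\begin{aligned}
\cG(y)&=\frac{1+f(y)}{\sqrt y}\Big[\iint_{x<y}w(G+A)f(y+\omega)+\iint_{x+\omega<y}wGf(y-\omega)\Big],\\
\nu(y)&=\frac1{\sqrt y}\Big[\iint_{x<y}wG(1+f(y+\omega))+\iint_{x+\omega<y}w(G+A)(1+f(y-\omega))\Big].
\end{aligned}
\end{equation}
Double integrals without differentials are taken in $x,\omega>0$. We will use two rearrangements of this equation. The first is
\begin{equation}\label{Split}
\begin{aligned}
\partial_tf\ =\ Df&+\frac{1+f(y)}{\sqrt y}\iint_{x<y}wAf(y+\omega)-\frac{f(y)}{\sqrt y}\iint_{x+\omega<y}wA(1+f(y-\omega)),\\
Dv(y)\ =\ &\frac1{\sqrt y}\iint_{x<y}wG\,[v(y+\omega)-v(y)]+\frac1{\sqrt y}\iint_{x+\omega<y}wG\,[v(y-\omega)-v(y)].
\end{aligned}
\end{equation}
For the second, given $a,b,\omega>0$, put
\[
y_1=a,\quad y_2=b+\omega,\quad y_3=a+\omega,\quad y_4=b,\qquad \kappa=\int_0^{\min\{a,b\}}w(x,\omega)\dd x .
\]
Note that $y_1+y_2=y_3+y_4$ and $\min\{a,b\}=\min_iy_i$. The quartic terms cancel under the exchange $a\leftrightarrow b$, and we obtain
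\begin{equation}\label{Weak}
\begin{gathered}
\int_0^\infty(\cG-\nu f)\,\phi\sqrt y\dd y=\iiint\kappa\,Y\,\Delta\phi\dd a\dd b\dd\omega,\\
Y=f(y_1)f(y_2)\big(1+f(y_3)+f(y_4)\big),\qquad \Delta\phi=\phi(y_3)+\phi(y_4)-\phi(y_1)-\phi(y_2).
\end{gathered}
\end{equation}

These identities hold for any kernel $w\ge0$ satisfying
\begin{equation}\label{W}
w(x,\omega)\le C_*\,x^{-1/2}\vartheta(\omega),\qquad \vartheta(\omega)=1+\omega^{-3/4},
\end{equation}
provided $f\ge0$ obeys the upper bounds in \eqref{Adm}. Indeed, \eqref{Basic} and \eqref{GA} then give $\cG\le C$ and $\nu\le C\jy^{1/2}$. Also, \eqref{Weak} converges absolutely when $|\phi|\le C(y^{-1/2}+y)$, because in that case
\begin{equation}\label{Abs}
\kappa\,|\phi(y_i)|\le C\vartheta(\omega)\big(1+y_1^{3/2}+y_2^{3/2}\big),\qquad \int_0^{y_2}\vartheta\dd\omega\le C(1+y_2).
\end{equation}
Taking $\phi=1$ and $\phi=y$ shows that the mass and the energy are conserved.

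\section{Two sum rules and the size of the dielectric function}

\subsection{Two sum rules}

Let $\bar e=\sE/\sM$ and $\Lambda(r)=1+\dfrac{g\sM}{2(\bar e+r)}$.

\begin{lemma}\label{SumRules}
Let $f>0$ be bounded, with mass $\sM$ and energy $\sE$. There is an absolute constant $C$ such that, for all $y,\omega>0$,
\begin{align}
\int_0^y wA\dd x\ &\le\ \frac{Cg\sqrt{y(y+\omega)}}{\Lambda(y+\omega)},\label{SR1}\\
\int_0^\infty(x+\omega)\,w_-A\dd x\ &\le\ \pi g\,\omega^2.\label{SR2}
\end{align}
Moreover, $\Re\eps_+\ge1$.
\end{lemma}

\begin{proof}
By \eqref{GA} and \eqref{Kernel},
\begin{equation}\label{wA}
w_\pm A=\frac{g\,p_\pm^2}{2\sqrt{x(x+\omega)}}\,\frac{\Im\eps_\pm}{|\eps_\pm|^2}.
\end{equation}
For $\zeta>0$ we have $\log\big|\frac{\zeta+\sqrt a}{\zeta-\sqrt a}\big|\ge\frac{2\zeta\sqrt a}{a+\zeta^2}$. Jensen's inequality therefore gives
\begin{equation}\label{ReH}
\Re H(-\zeta)=-\Re H(\zeta)\ \ge\ \zeta\int_{\mathbb R^3}\frac{f\dd k}{|k|^2+\zeta^2}\ \ge\ \frac{\zeta\sM}{\bar e+\zeta^2}.
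\end{equation}

{\it Step 1: The branch $p_+$.}
By \eqref{Branches} and \eqref{ReH}, $\Re\eps_+\ge\Lambda(x+\omega)\ge1$. Since $\Im\eps_+/|\eps_+|^2\le1/(2\Re\eps_+)$ and $p_+^2\le4(x+\omega)$, we get
$w_+A\le g\sqrt{(x+\omega)/x}\,/\Lambda(x+\omega)$. This proves \eqref{SR1} for $w_+$.

{\it Step 2: A Herglotz function.}
Fix $\omega$. For $\Im x\ge0$, let $z=\sqrt x$ and $\zeta=\sqrt{x+\omega}$, both taken in the closed first quadrant, and set
\[
Z(x)=z(\zeta-z)+\frac g2\,z\,\big[H(z)-H(\zeta)\big].
\]
This function is holomorphic in the upper half-plane, continuous up to the real axis, and $O(1+|x|^{1/2})$. For $\eta>0$ we have $H(i\eta)=2\pi i\int f(a)\arctan(\sqrt a/\eta)\dd a$. Thus $H(i\eta)/i$ is real and decreasing in $\eta$. The boundary values of $Z$ fall into three cases.
\begin{itemize}
\item If $x>0$, then $Z=\sqrt x\,p_-\eps_-$, so $\Im Z>0$.
\item If $-\omega<x<0$, then $z=i\sqrt{|x|}$, $\zeta>0$, and $zH(z)$ is real. By \eqref{ReH},
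\begin{equation}\label{Middle}
\Im Z=\sqrt{|x|}\,\Big(\zeta-\frac g2\Re H(\zeta)\Big)\ \ge\ \Lambda(\omega)\sqrt{|x|(x+\omega)} .
\end{equation}
\item If $x<-\omega$, then $z=i\eta_1$ and $\zeta=i\eta_2$ with $\eta_1>\eta_2>0$. The first term of $Z$ equals $\omega\eta_1/(\eta_1+\eta_2)$, and the second is real and nonnegative. So $Z$ is real and $Z\ge\omega/2$.
\end{itemize}
By the Phragm\'en--Lindel\"of principle, $\Im Z$ is the Poisson integral of its nonnegative boundary values. Hence $N=-1/Z$ maps the upper half-plane into itself. By Nevanlinna's representation theorem,
\begin{equation}\label{Nev}
N(x)=\alpha+\gamma x+\int\Big(\frac1{s-x}-\frac s{1+s^2}\Big)\dd\mu(s),\qquad\alpha\in\mathbb R,\quad\gamma\ge0,\quad\mu\ge0 .
\end{equation}
The boundary values above show that $\mu$ is supported in $[-\omega,\infty)$, and that $\dd\mu=\pi^{-1}\Im N(s)\dd s$ on $(0,\infty)$. For $x>0$ we have $p_-\le\omega/\sqrt{x+\omega}$, so \eqref{wA} yields
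\begin{equation}\label{wN}
w_-A=\frac{g\,p_-^3}{2\sqrt{x+\omega}}\,\Im N(x)\ \le\ \frac{g\,\omega^3}{2(x+\omega)^2}\,\Im N(x).
\end{equation}

{\it Step 3: The branch $p_-$.}
For $x_2<x_1<-\omega$, the representation \eqref{Nev} gives
\[
\int\Big(\frac1{s-x_1}-\frac1{s-x_2}\Big)\dd\mu(s)\ \le\ N(x_1)-N(x_2)\ \le\ \frac2\omega .
\]
Letting $x_2\to-\infty$ and $x_1\to-\omega$, we find $\int_0^\infty(x+\omega)^{-1}\Im N\dd x\le2\pi/\omega$. Together with \eqref{wN}, this is \eqref{SR2}.

Next, we insert \eqref{Middle} into the Poisson integral at the point $i\eta$. We use the interval $(-\eta/2,-\eta/4)$ if $\eta\le\omega$, and the interval $(-\omega,0)$ otherwise. This gives
\[
\Im Z(i\eta)\ \ge\ c\,\Lambda(\omega)\,\eta^{1/2}\omega^2(\eta+\omega)^{-3/2}.
\]
By \eqref{Nev}, $\int_{\eta/2}^\eta\Im N\dd x\le2\pi\eta\Im N(i\eta)\le2\pi\eta/\Im Z(i\eta)$. Hence \eqref{wN} implies
\[
\int_{\eta/2}^\eta w_-A\dd x\ \le\ \frac{Cg\,\omega\sqrt\eta}{\Lambda(\omega)\sqrt{\eta+\omega}}\ \le\ \frac{Cg\sqrt{\eta\omega}}{\Lambda(\omega)} .
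\]
Summing over $\eta=2^{-j}y$, $j\ge0$, proves \eqref{SR1} for $w_-$.
\end{proof}

\subsection{The size of the dielectric function}

Only $\eps_-$ can be small. We call $\cR=\{(x,\omega):|\eps_-|<1/2\}$ the resonant set.

\begin{lemma}\label{Resonant}
Let $0<f\le B$ have mass $\sM$ and energy $\sE$.
\begin{itemize}
\item[(A)] There are $\omega_0,x_0,C$, depending only on $g,B,\sM,\sE$, such that on $\cR$
\[
\omega\le\omega_0,\qquad\text{and}\qquad\omega\le C\,x\,F(x-2)\quad\text{if }x\ge x_0 .
\]
\item[(B)] If also $ce^{-\beta y}\le f\le K\jy^{-2}$, then $|\eps_-|^{-1}\le C'(1+\omega^{-1/12})$ for all $x,\omega>0$, where $C'$ depends in addition on $c,\beta,K$. In particular, \eqref{W} holds.
\end{itemize}
\end{lemma}

\begin{proof}
Write $z=\sqrt x$, $\zeta=\sqrt{x+\omega}$, $p=\zeta-z$ and $u(s)=sf(s^2)$. The quantity $\Re(L_a(\zeta)-L_a(z))$ is nonpositive if $\sqrt a>\zeta$, and it is always at most $\log(1+p/|z-\sqrt a|)$. Therefore, on $\cR$,
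\begin{equation}\label{Res}
\frac12\ \le\ 1-\Re\eps_-\ \le\ \pi g\int_0^\zeta u(s)\,j_p(z-s)\dd s,\qquad j_p(r)=\frac1p\log\Big(1+\frac p{|r|}\Big).
\end{equation}
We will use the elementary bounds
\[
j_p(r)\le\frac1{|r|},\qquad\|j_p\|_{L^2}=Cp^{-1/2},\qquad\int_{|r|<l}j_p\dd r\le C\log\Big(2+\frac lp\Big).
\]
Since $\|u\|_{L^2}^2\le CB\sM$, the Cauchy--Schwarz inequality in \eqref{Res} gives $p\le C$.

Let $z$ be large. The region $s<z/2$ contributes $O(F(0)/z)$ to \eqref{Res}. The region where $s>z/2$ and $|s-z|>1/z$ contributes $O(zF(x/4))=O(z^{-2})$. So for $x\ge x_0$,
\begin{equation}\label{Near}
\frac14\ \le\ \pi g\int_{|s-z|\le1/z}u(s)\,j_p(z-s)\dd s .
\end{equation}
On this interval $\int u^2\le zBF(x-2)$. Hence $p\le CzF(x-2)$, and
\[
\omega=p(z+\zeta)\le Czp\le CxF(x-2)\le Cx^{-1/2}.
\]
For $x\le x_0$, the bound $p\le C$ already gives $\omega\le C$. This proves (A).

For (B) we may assume $(x,\omega)\in\cR$. Let $L=\log(2+1/\omega)$. If $x\ge x_0$, then $u\le CKz^{-3}$ in \eqref{Near}, which gives $z^3\le C'L$. If $x\le x_0$, then $u\le B\zeta$ and $\zeta/p\le C/\omega$ in \eqref{Res}, which gives $1\le C\zeta L$. In both cases $x\le C'L^{2/3}$ and $\zeta\ge c'/L$. Since $\omega/p\ge\zeta$, we conclude from \eqref{GA} that
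\[
|\eps_-|\ \ge\ \Im\eps_-\ \ge\ c'\zeta e^{-\beta x}\ \ge\ c'L^{-1}e^{-C'L^{2/3}}\ \ge\ c''e^{-L/12}.\qedhere
\]
\end{proof}

\section{Global well-posedness}

\begin{proposition}\label{GWP}
Let $f_0$ be admissible and $T>0$. Then \eqref{Eq} has exactly one solution on $[0,T]$. It conserves the mass and the energy, and it satisfies \eqref{Growth}.
\end{proposition}

\begin{proof}
We will use the following minimum principle twice. Suppose that the total jump rate of the operator $D$ in \eqref{Split} is bounded. If $v$ is bounded, $v(0)\ge0$, and $\partial_tv\ge Dv-\alpha v$ with $\alpha$ bounded from below, then $v\ge0$. This follows from Duhamel's formula and Gronwall's lemma for $\|v_-\|_{L^\infty}$.

{\it Step 1: Truncated equations and the upper bound.}
For $n\ge0$, let $w^n$ be the kernel \eqref{Kernel} with $|\eps_\pm|^{-2}$ replaced by
$\min\{|\eps_\pm|^{-2},\,4+n\mathbf 1_{x\le n}\}$, and let $w^{n,m}=w^n\mathbf 1_{\omega\le m}$. These kernels are at most $w$, so the sum rules apply to them. They satisfy \eqref{W} with a constant depending on $n$, and
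\[
|w^n[f]-w^n[\tilde f]|\le C_n\|H-\tilde H\|_{L^\infty}\,(x(x+\omega))^{-1/2}.
\]
For the kernel $w^{n,m}$, the rate $\nu$ is bounded and the jumps have length at most $m$. It follows that $f\mapsto\cG[|f|]-\nu[|f|]f$ is locally Lipschitz for the norm
$\|\jy^2f\|_{L^\infty}+\|\jy^{5/2}f\|_{L^1}$.
Picard's theorem gives a local solution. It is positive, and it conserves $\sM$ and $\sE$.

By \eqref{SR1}, and since $g/\Lambda(a)\le\min\{g,2(\bar e+a)/\sM\}$,
\[
\frac1{\sqrt y}\iint_{x<y}wAf(y+\omega)\ \le\ C\int_0^\infty\frac{g}{\Lambda(a)}\,f(a)\sqrt a\dd a\ \le\ C_0\min\{g\sM,\bar e\}=\Omega .
\]
Thus \eqref{Split} gives $\partial_tf\le Df+\Omega(1+f)$, and the minimum principle yields \eqref{Growth}.

From now on, $B=(1+\|f_0\|_{L^\infty})e^{\Omega T}$. Constants may depend on $g$, $T$ and $f_0$. They do not depend on $m$, and they depend on $n$ only when this is indicated.

{\it Step 2: Decay, and the limit $m\to\infty$.}
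Write $w^n=w^0+w^*$, and split $\cG$, $\nu$ and $D$ in the same way. We have $0\le w^*\le w_-$, and $w^*$ is supported in $\cR\cap\{x\le n\}$, where $\omega\le\omega_0$. Since $1\le|\eps_+|\le1+C/p_+$,
\begin{equation}\label{w0}
c\,x^{-1/2}\min\{1,x+\omega\}\ \le\ w^0\ \le\ Cx^{-1/2}.
\end{equation}
Define the total resonant rate and the decay constant by
\[
\Gamma(t)=\iint w^*(G+A),\qquad K(t)=\|\jy^2f(t)\|_{L^\infty}.
\]
Note that $\Gamma\le C_n$. From \eqref{Basic}, \eqref{GA} and \eqref{GainLoss},
\begin{equation}\label{Rates}
\cG^0\le C,\qquad\nu^0\le C\jy^{1/2},\qquad\cG^*+\nu^*\le C\Gamma y^{-1/2}.
\end{equation}
Let $y\ge1+2\omega_0$. Then $\cG^*(y)\le C\Gamma Ky^{-2}$. To bound $\cG^0$, we split the second integral in \eqref{GainLoss} according to whether $a=y-\omega$ is smaller or larger than $y/2$:
\[
\sqrt y\,\cG^0(y)\le CF(y)+CF(y/2)\int_0^{y/2}f(a)\sqrt a\dd a+\frac{CK}{y^2}\iint\frac{F(x+\omega)}{\sqrt x}.
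\]
The last integral is a multiple of $\sE$. Hence $\cG^0(y)\le C(1+K)y^{-2}$, and
\begin{equation}\label{Decay}
K(t)\le C+C\int_0^t(1+\Gamma)K\dd s .
\end{equation}
Next, let $\phi$ be equal to $y^2$ on $[0,R]$ and be continued affinely. Since $0\le\phi''\le2$, we have $\Delta\phi\le2\omega(a-b)_+\le2y_1y_2$. Inserting this into \eqref{Weak} and letting $R\to\infty$, we get, for any kernel satisfying \eqref{W},
\begin{equation}\label{Moment}
\int f(t)\,y^{5/2}\dd y\ \le\ C+CC_*\int_0^t\Big(1+\int f(s)\,y^{5/2}\dd y\Big)\dd s .
\end{equation}
All these upper estimates remain true with the cutoff $\omega\le m$. So the solutions of Step 1 exist on $[0,T]$, and they satisfy the upper bounds in \eqref{Adm} uniformly in $m$.

We now describe a compactness argument that will be used twice. Let $f_j$ be solutions of truncated equations for which \eqref{W} and the upper bounds in \eqref{Adm} hold uniformly. Then $|\partial_tf_j|\le C$. Along a subsequence, $f_j(t)\rightharpoonup f(t)$ weakly-$*$ in $L^\infty$ for every $t$, and the mass and the energy pass to the limit. By \eqref{DefH}, $H_j\to H$ pointwise, so the kernels converge pointwise. In \eqref{Weak} with $\phi\in C_c$, the region $y_1+y_2>R$ contributes $O(1/R)$ uniformly in $j$, by the moment bound. On the remaining region, $\kappa_j$ converges in $L^1$ by \eqref{W}. Each term of $Y_j$ is a product of values of $f_j$ at linearly independent linear forms in $(a,b,\omega)$, so $Y_j\rightharpoonup Y$ weakly-$*$. We can therefore pass to the limit in the equation.

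Letting $m\to\infty$, we obtain a solution $f=f^n$ for the kernel $w^n$. It is positive, since $\nu\le C_n\jy^{1/2}$, and it satisfies \eqref{Growth}, \eqref{Decay} and \eqref{Moment}. The next two steps estimate it uniformly in $n$.

{\it Step 3: A Gaussian lower bound.}
The bounds on $B,\sM,\sE$ provide $y_*\in(0,1)$ with $F(2y_*)\ge c$. In the first integral of $\cG^0$ we keep only $x<\min\{y,y_*\}$, where $G+A\ge c$. If $y<y_*$, we also keep only $\omega>y_*$. By \eqref{w0}, this gives
\begin{equation}\label{Gain1}
\cG^0(y)\ \ge\ c_1\jy^{-1/2}F(y).
\end{equation}
By \eqref{SR2}, $\int w^*A\dd x\le\pi g\omega\mathbf 1_{\omega\le\omega_0}$. So the last term of \eqref{Split}, for the kernel $w^*$, is at least $-Cf(y)$. Altogether,
\begin{equation}\label{Super}
\partial_tf\ \ge\ D^*f+c_1\jy^{-1/2}F(y)-C_1\jy^{1/2}f .
\end{equation}

Let $\beta$ be the exponent in the lower bound for $f_0$, and let $\beta_1=\beta+1$. For a large $R\ge1$, define
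\[
\uf(t,y)=\lambda\,\theta(y)\,e^{-C_1t\sqrt{y+R}},\qquad
\theta(y)=\begin{cases}1+\beta(R-y),&y\le R,\\ e^{-\beta(y-R)},&y\ge R,\end{cases}
\]
where $\lambda>0$ is so small that $\uf(0)\le f_0$. The function $\uf$ is convex and decreasing in $y$. For large $R$, its logarithmic slope $q=-\partial_y\uf/\uf$ satisfies
\begin{equation}\label{Slope}
q\le\beta_1,\qquad q\le CR^{-1/2}\jy .
\end{equation}

Suppose that $f\ge\uf/2$ on $[0,t_1]\times[0,n+\omega_0]$. When $x+\omega<y$, both jumps $y\to y\pm\omega$ appear in $D^*$ with the same rate, and their joint contribution to $D^*\uf$ is nonnegative by convexity. Hence
\[
D^*\uf(y)\ \ge\ -\frac{q\,\uf(y)}{\sqrt y}\iint_{x<y<x+\omega}w^*G\,\omega .
\]
On the support of this integral, $G\le CF(y)$, and $A\ge\frac12\omega\uf(y+\omega_0)\ge c\,\omega\uf(y)$. The constants here do not depend on $R$ or $\lambda$. Using \eqref{SR1} for $y\le1$ and \eqref{SR2} for $y\ge1$, we also have
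\[
\frac1{\sqrt y}\iint_{x<y<x+\omega}w^*A\ \le\ C\jy^{-3/2}.
\]
Therefore $D^*\uf\ge-Cq\jy^{-3/2}F(y)\ge-CR^{-1/2}\jy^{-1/2}F(y)$. We fix $R$ so large that $CR^{-1/2}\le c_1$. By \eqref{Super}, the function $v=f-\uf$ then satisfies
\[
\partial_tv\ \ge\ D^*v-C_1\sqrt{y+R}\,v .
\]
The jump rate of $D^*$ is at most $C_n$, so $f\ge\uf$ on $[0,t_1]\times(0,\infty)$. Since $|\partial_tf|\le C_n$, the hypothesis $f\ge\uf/2$ persists on $[0,n+\omega_0]$ for a further time independent of $t_1$. By iteration we reach $T$, and
\begin{equation}\label{Lower}
f(t,y)\ \ge\ c\,e^{-\beta_1y}\qquad\text{for }t\le T .
\end{equation}

{\it Step 4: The resonant rate is bounded.}
By \eqref{Lower} and Lemma \ref{Resonant}, $\Gamma(t)$ is bounded in terms of $K(t)$, uniformly in $n$. So \eqref{Decay} provides $t_0>0$, independent of $n$, with $\Gamma\le C$ on $[0,t_0]$. For later times we need a lower bound that adapts to the solution. Set
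\[
\Phi(t,y)=\int_0^\infty f(t,a)\min\{1,e^{\beta_1(a-y)}\}\dd a .
\]
Then $F\le\Phi\le C\jy^{-3/2}$, and $e^{-\beta_1h}\Phi(y)\le\Phi(y+h)\le\Phi(y)$ for $h\ge0$. Let $0<\lambda\le1/T$ be a new small parameter, and suppose that
\begin{equation}\label{Boot}
f\ \ge\ \lambda t\,\Phi^2\qquad\text{on }[0,t_1]\times[0,n+\omega_0].
\end{equation}

We first bound $\Gamma$. On the support of $w^*$ with $x\ge x_0$, we have
\[
A\ge c\lambda t\,\omega\,\Phi(x)^2,\qquad G+A\le C\Phi(x),\qquad\omega\le Cx\,\Phi(x),
\]
where the last inequality is Lemma \ref{Resonant}(A). Hence $(G+A)/A\le Cx/(\lambda t\omega^2)$. For $x\le x_0$, \eqref{Lower} gives $(G+A)/A\le C/\omega$. In both regions we integrate in $x$ using \eqref{SR2}, and then over $\omega\le\omega_0$. We obtain $\Gamma\le C+C/(\lambda t)$, that is,
\begin{equation}\label{GammaBound}
\lambda t\,\Gamma(t)\le C\qquad\text{for }t\le t_1,
\end{equation}
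with $C$ independent of $\lambda$.

We now improve \eqref{Boot} by a factor $2$. For $y\ge1$, keep $x<1<y-\omega$ in the second integral of $\cG^0$. There $G\ge F(1+\omega)\ge ce^{-\beta_1\omega}$ by \eqref{Lower}. So $\sqrt y\,\cG^0(y)$ controls the part of $\Phi(y)$ coming from $1<a<y$. The part coming from $a<1$ is at most $Ce^{-\beta_1y}\le CF(y)$. In view of \eqref{Gain1},
\begin{equation}\label{Gain2}
\cG^0(y)\ \ge\ c_2\,y^{-1/2}\Phi(y)\qquad\text{for }y\ge1 .
\end{equation}
Next let $y\ge1+4\omega_0$. By \eqref{Weak} for the kernel $w^0$, $\int\cG^0\sqrt a\dd a=\int\nu^0f\sqrt a\dd a\le C$. By \eqref{GainLoss}, $\int_{y/2}^\infty\cG^*\dd a\le C\Gamma y^{-1/2}F(y/4)$. The range $a<y/2$ contributes an exponentially small amount to $\partial_t\Phi$, by \eqref{Rates}. Thus
\[
\partial_t\Phi(y)\ \le\ Cy^{-1/2}+C\Gamma y^{-2}.
\]
Let $\Psi=2\lambda t\Phi^2$. Combining the last estimate with \eqref{Rates}, \eqref{GammaBound} and $\Phi\le Cy^{-3/2}$, we find
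\[
\partial_t\Psi+\nu\Psi\ \le\ C\big(\lambda+y^{-1/2}\big)\,y^{-1/2}\Phi .
\]
Choose $\bar y$ large and $\lambda$ small, independently of $n$, so that $C(\lambda+\bar y^{-1/2})\le c_2$. For $y\ge\bar y$, \eqref{Gain2} gives $\partial_t(f-\Psi)\ge-\nu(f-\Psi)$, and so $f\ge\Psi$. For $y\le\bar y$, the same inequality follows from \eqref{Lower} after decreasing $\lambda$.

We have shown that \eqref{Boot} implies $f\ge2\lambda t\Phi^2$. By \eqref{Lower}, $f-\lambda t\Phi^2\ge f/2$ is then bounded below by a positive constant on $[0,n+\omega_0]$. Since $f$ and $\Phi$ are Lipschitz in time, \eqref{Boot} extends from $t_1=0$ to $t_1=T$. Hence \eqref{GammaBound} holds on $[0,T]$. Together with the bound on $[0,t_0]$, it gives $\Gamma\le C$ on $[0,T]$.

{\it Step 5: The limit $n\to\infty$.}
By \eqref{Decay} and Step 4, $K(t)\le C$. By \eqref{Lower} and Lemma \ref{Resonant}(B), the kernels $w^n$ satisfy \eqref{W} uniformly in $n$. Then \eqref{Moment} is uniform as well, and the compactness argument of Step 2 applies. The limit $f$ satisfies \eqref{Lower}, so its dielectric function does not vanish, and $w^n[f^n]\to w[f]$ pointwise. Thus $f$ is a solution of \eqref{Eq} on $[0,T]$. It conserves $\sM$ and $\sE$, and it satisfies \eqref{Growth}.

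{\it Step 6: Uniqueness.}
Let $f,\tilde f$ be two solutions with the same initial datum. Put
\[
h=f-\tilde f,\qquad\phi=y^{-1/2}+y,\qquad d(t)=\int|h|\,\phi\sqrt y\dd y=\int|h|\,(1+y^{3/2})\dd y .
\]
For $z>0$ and $\delta=\min\{d,1/2\}$, we split \eqref{DefH} according to whether $|z-\sqrt a|\ge\delta(z+\sqrt a)$ or not. On the first set, $|L_a(z)|\le\pi+\log(1/\delta)$. On the second we use $|h|\le C\langle a\rangle^{-2}$, which gives a contribution of at most $C\delta\log(1/\delta)$. Therefore
\[
\|H-\tilde H\|_{L^\infty}\le Cd\log(2+1/d).
\]
By Lemma \ref{Resonant}(B), both kernels satisfy \eqref{W}, and
\[
|w-\tilde w|\ \le\ \frac{C(1+\omega^{-1/4})}{\sqrt{x(x+\omega)}}\,\|H-\tilde H\|_{L^\infty}\ \le\ Cx^{-1/2}\vartheta(\omega)\,d\log(2+1/d).
\]
By \eqref{Weak},
\[
d'=\iiint\big[(\kappa-\tilde\kappa)Y+\tilde\kappa(Y-\tilde Y)\big]\,\Delta(\phi\operatorname{sgn}h)\dd a\dd b\dd\omega .
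\]
The first term is at most $Cd\log(2+1/d)$, by \eqref{Abs} and the moment bound. We expand $Y-\tilde Y$ into four terms, each containing one factor $h(y_i)$.

For $i=3$, we use \eqref{Abs} and the variables $y_1,y_2,y_3$, so that $\omega=y_3-y_1$. The functions $(1+y^{3/2})f$ and $(1+y^{3/2})\tilde f$ lie in $L^1\cap L^\infty$, so their convolutions with $\vartheta$ are bounded. This term is thus at most $Cd$. The case $i=4$ is the same, with $\omega=y_2-y_4$.

For $i=1$, we use the standard cancellation for hard spheres (see \cite{MW}). Since $y_3+y_4-y_1=y_2$,
\[
\tilde\kappa\,h(y_1)\Delta(\phi\operatorname{sgn}h)\le\tilde\kappa\,|h(y_1)|\big(\phi(y_2)+\phi(y_3)+\phi(y_4)-\phi(y_1)\big)\le C\vartheta(\omega)|h(y_1)|\big(1+y_2^{3/2}\big).
\]
For $i=2$, the same bound holds with $y_1$ and $y_2$ exchanged. Integrating over $\omega<y_2$ and using the moment bound, we see that both terms are at most $Cd$. Hence $d'\le Cd\log(2+1/d)$, and Osgood's lemma gives $d\equiv0$.
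\end{proof}

\section{Condensation in infinite time}

We define the entropy and a lower bound for its production by
\begin{gather*}
\mathcal S[f]=\int_0^\infty s(f)\sqrt y\dd y,\qquad s(f)=(1+f)\log(1+f)-f\log f,\\
\mathcal D[f]=\iiint\kappa\prod_{i=1}^4(1+f(y_i))\,\big(\sigma(y_1)\sigma(y_2)-\sigma(y_3)\sigma(y_4)\big)^2\dd a\dd b\dd\omega,
\end{gather*}
where $\sigma=\sqrt{f/(1+f)}$. For every $\tau>0$ we have
\begin{equation}\label{EntropyBound}
s(f)\le\tau yf-\log(1-e^{-\tau y}),\qquad s(f)\le C\sqrt f .
\end{equation}
The next lemma follows the entropy method of \cite{Lu1,EV2}. The additional point is a lower bound for $\kappa$ that does not involve $\|f\|_{L^\infty}$.

\begin{lemma}\label{Limit}
Let $f_j$ be admissible functions with mass $\sM$ and energy $\sE$. Suppose that $\inf_j\mathcal S[f_j]>0$ and $\mathcal D[f_j]\to0$. Then a subsequence converges in $L^1_{\rm loc}((0,\infty))$ to $(\mu^{-1}e^{\beta y}-1)^{-1}$, for some $\mu\in(0,1]$ and $\beta>0$.
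\end{lemma}

\begin{proof}
If $I\subset(0,\infty)$ is compact, then $\int_I|L_a(z)|\dd z\le C_I\sqrt a$, so $\int_I|H_j|\dd z\le C_I\sM$. Fix $\delta\in(0,1)$. By Chebyshev's inequality, for each $\omega\le1/\delta$ we have $|\eps_+|\le C_\delta$ for at least half of the points $x\in[\delta/2,\delta]$. Hence $\kappa_j\ge c_\delta$ when $a,b\ge\delta$ and $\omega\le1/\delta$. Setting
\[
X_j=\sigma_j(a)\sigma_j(b+\omega)-\sigma_j(a+\omega)\sigma_j(b),
\]
we conclude that
\begin{equation}\label{Small}
(1+f_j(a))\,X_j^2\to0\qquad\text{in }L^1_{\rm loc}((0,\infty)^3).
\end{equation}

Along a subsequence, $\sigma_j\rightharpoonup\sigma$ weakly-$*$, with $0\le\sigma\le1$. The energy bound shows that $\sigma$ is integrable. If $\sigma=0$, then $f_j\to0$ locally in measure, and \eqref{EntropyBound} gives $\mathcal S[f_j]\to0$. So $\sigma\ne0$. By \eqref{Small},
\[
\sigma(a)\sigma(b+\omega)=\sigma(a+\omega)\sigma(b)\quad\text{a.e.}
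\]
Integrating in $b$ and then in $a$, we see that $P(r)=\int_r^\infty\sigma$ satisfies $P(r)P(\omega)=P(r+\omega)P(0)$. Thus $\sigma(y)=\sqrt\mu\,e^{-\beta y/2}$, with $\mu\in(0,1]$ and $\beta>0$.

We now average $X_j$ over $(b,\omega)\in[1,2]^2$. The averages of $\sigma_j(b+\omega)$, $\sigma_j(b)$ and $\sigma_j(a+\omega)$ converge, locally uniformly in $a$. Therefore
\[
\int_1^2\!\!\int_1^2X_j\dd b\dd\omega=c_3\big(\sigma_j(a)-\sigma(a)\big)+o(1),\qquad c_3=\int_1^2\!\!\int_1^2\sigma(b+\omega)\dd b\dd\omega>0,
\]
uniformly for $a\in[\delta,1/\delta]$. By \eqref{Small}, $\sigma_j\to\sigma$ in $L^2([\delta,1/\delta])$. Let $E_j$ be the subset of $[\delta,1/\delta]$ where $\sigma_j\ge(1+\sigma(\delta))/2$. For large $j$, the average above is bounded below on $E_j$ by a positive constant. So \eqref{Small} also gives $\int_{E_j}f_j\dd a\to0$. Outside $E_j$, the functions $f_j$ are uniformly bounded. Hence $f_j\to\sigma^2/(1-\sigma^2)$ in $L^1([\delta,1/\delta])$.
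\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Parts (I) and (II) follow from Proposition \ref{GWP}, since $T$ is arbitrary.

For (III), note that $\psi=s'(f)=\log(1+1/f)$ is at most $C_T\jy$ on $[0,T]$. It is therefore an allowed test function in \eqref{Weak}. Let $U=f(y_1)f(y_2)(1+f(y_3))(1+f(y_4))$, and let $U'$ be the same quantity with $a$ and $b$ exchanged. Then $\Delta\psi=\log(U/U')$, and symmetrizing in $a,b$ gives
\[
\frac{\mathrm d}{\mathrm dt}\mathcal S[f]=\frac12\iiint\kappa\,(U-U')\log\frac U{U'}\dd a\dd b\dd\omega\ \ge\ 2\,\mathcal D[f].
\]
By \eqref{EntropyBound}, the entropy is bounded in terms of $\sE$. Hence $\mathcal S[f(t)]\ge\mathcal S[f_0]>0$ and $\int_0^\infty\mathcal D[f(t)]\dd t<\infty$. Consequently, there is a set $\mathcal T$ of finite measure such that $\mathcal D[f(t)]\to0$ as $t\to\infty$ outside $\mathcal T$.

Let $t_j\to\infty$ with $t_j\notin\mathcal T$. By Lemma \ref{Limit}, a subsequence of $f(t_j)$ converges in $L^1_{\rm loc}((0,\infty))$ to $f_\infty=(\mu^{-1}e^{\beta y}-1)^{-1}$, whose energy is at most $\sE$. The ratio $(\text{mass})^5/(\text{energy})^3$ of $f_\infty$ is a constant multiple of $\mathrm{Li}_{3/2}(\mu)^5/\mathrm{Li}_{5/2}(\mu)^3$. This increases with $\mu$, because $\mathrm{Li}_{3/2}^2\le\mathrm{Li}_{1/2}\mathrm{Li}_{5/2}$. So the mass of $f_\infty$ is at most $\sM_c(\sE)$. The energy bound prevents mass from escaping to infinity, and therefore
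\[
\lim_{j\to\infty}\int_{|k|>\rho}f(t_j,k)\dd k=\int_{|k|>\rho}f_\infty\dd k\ \le\ \sM_c(\sE)
\]
along the subsequence. Since the sequence $t_j$ was arbitrary, the conservation of mass gives \eqref{Cond}.

As $\rho$ is arbitrary, \eqref{Cond} forces $\|f(t)\|_{L^\infty}\to\infty$ outside $\mathcal T$. For large $t$, the interval $[t,t+1]$ contains a time $t'\notin\mathcal T$. Applying (I) and (II) with initial datum $f(t)$, we get
\[
1+\|f(t)\|_{L^\infty}\ \ge\ e^{-\Omega}\big(1+\|f(t')\|_{L^\infty}\big)\ \longrightarrow\ \infty .\qedhere
\]
\end{proof}

\end{document}
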